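\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\ve}{\varepsilon}

\title{Non-Gaussian Fixed Points and Critical Limits\\ of the Hierarchical Ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Dyson's hierarchical ferromagnet with $n$-component spins and any block size.
By global bifurcation from the Gaussian fixed point, we prove that its renormalization map
has a $k$-well fixed point in every dimension $2<d<2k/(k-1)$. The case $k=2$ is the
Wilson--Fisher fixed point. We also prove, for every $2<d<4$, that the rescaled total spin
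of the critical Ising, $O(n)$ and $|\varphi|^4$ models converges in law to a non-Gaussian
fixed point of this type. The proofs need neither a small parameter nor a computer.
\end{abstract}

\begin{description}
\item[{\it Keywords:}] hierarchical model; renormalization; Wilson--Fisher fixed point;
global bifurcation; total positivity
\item[{\it 2020 Mathematics Subject Classification:}] 82B28; 82B27; 47J15; 45G10; 60F05.
\end{description}

\section{Introduction}

A ferromagnet is a large collection of spins that prefer to point in the same direction.
At high temperature the spins are nearly independent and their sum is asymptotically Gaussian.
At the critical temperature they are correlated over all distances. Wilson's theory predicts
that, below four dimensions, their sum then has a non-Gaussian limit, which is a fixed point of
a renormalization map. In Dyson's hierarchical model this map is an explicit integral operator.
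We prove the prediction for that model throughout the range $2<d<4$.

To describe the model, fix integers $n\ge1$ and $N\ge2$ and a real dimension $d>2$. Put
\[
\alpha=N^{-\frac{d-2}{2d}},\quad q=\alpha^2,\quad \sigma=N\alpha,\quad J=N(1-q),\quad
b=\frac{Nq-1}{J},\quad p=\frac{2d}{d+2}.
\]
Thus $Nq>1$, $1<p<2$ and $\sigma^p=N$. Let $\rho$ be a rotation invariant probability measure
on $\R^n$ (an even one if $n=1$). At inverse temperature $\beta>0$, the spins
$s_1,\dots,s_{N^m}$ have the joint law proportional to
\begin{equation}\label{gibbs}
\exp\Big(\frac{\beta J}{2}\sum_{l=1}^m\sum_{B}\sigma^{-2l}\Big|\sum_{i\in B}s_i\Big|^2\Big)
\prod_i\rho(ds_i),
\end{equation}
where $B$ runs over the $N^{m-l}$ consecutive blocks of $N^l$ sites. The constant $J$ only fixes
the unit of temperature. The interaction decays like $|i-j|^{-a}$ with $a=1+2/d$, so $2<d<4$ is
the non-classical range $\frac32<a<2$.

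Let $\nu_m$ be the law of the rescaled total spin
$X_m=\sqrt\beta\,\sigma^{-m}\sum_i s_i$. Then $\nu_{m+1}=\cD\nu_m$, where $\cD\nu$ is formed as
follows: add $N$ independent variables of law $\nu$, divide by $\sigma$, reweight by
$e^{J|x|^2/2}$, and normalize. We write
\[
Z_\nu(x)=\int e^{x\cdot z}\,\nu(dz),\qquad f_\nu(x)=e^{-b|x|^2/2}Z_\nu(x).
\]
Up to a constant factor, $\cD$ acts on $f_\nu$ by
\begin{equation}\label{RG}
\cR f=P(f^N),\qquad Pg(x)=\E\,g\big(\alpha x+\sqrt{1-q}\,\xi\big),
\end{equation}
where $\xi$ has the standard Gaussian law $\gamma$ on $\R^n$.

Two positive fixed points of $\cR$ are trivial. The constant $f\equiv1$ is the Gaussian law, and
a multiple of $e^{-b|x|^2/2}$ is the high temperature law $\delta_0$. We regard radial functions
as functions of $t=|x|^2/2$, and a prime denotes $d/dt$. We say that a bounded positive radial
fixed point has {\it class $k$} if $f'$ has exactly $k-1$ zeros in $[0,\infty)$, all simple and
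positive, and $f'<0$ for large $t$. For $n=1$ this means that the potential $-\log f$ has $k$ wells.

\begin{thm}\label{main1}
Let $k\ge2$. For every $d$ with $2<d<2k/(k-1)$, the map $\cR$ has a fixed point $f$ of class $k$.
Every such $f$ is a multiple of $f_\nu$, where $\nu$ is a probability measure with $\cD\nu=\nu$.
This measure has an entire density, and
\begin{equation}\label{growth}
c|x|^p\le\log Z_\nu(x)\le C|x|^p\quad\text{for large }|x|
\end{equation}
with constants $c,C>0$. In particular $\nu$ is not Gaussian.
\end{thm}

By \eqref{growth}, the tail of $\nu$ is $O(\exp(-cr^{2d/(d-2)}))$.
We call $\rho$ {\it admissible} if $\log Z_\rho$ is a concave function of $t$ and lies between
two positive multiples of $|x|^{p_0}$ for large $|x|$, where $1\le p_0<2$ and $p_0\ne p$.
For $2<d<4$ this covers the Ising spin, the uniform measure on a sphere, and every density
proportional to $\exp(-a_4|s|^4-a_2|s|^2)$ with $a_4>0$.

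\begin{thm}\label{main2}
Let $2<d<4$ and let $\rho$ be admissible. There exists $\beta_c\in(0,\infty)$ such that
$\E|X_m|^2\to0$ if $\beta<\beta_c$, while $\E|X_m|^2\ge nb$ for all $m$ if $\beta\ge\beta_c$.
At $\beta=\beta_c$ the laws $\nu_m$ converge weakly, with all moments, to a non-Gaussian law
$\nu=\cD\nu$, which corresponds to a fixed point of class $2$.
\end{thm}

We do not prove that the fixed point of a given class is unique or hyperbolic.
In particular, we do not prove that the limit in Theorem \ref{main2} is independent of $\rho$.

Section 2 reviews earlier work and fixes notation. Section 3 sets up the bifurcation from
$f\equiv1$, and Section 4 continues each branch to $d=2$. Section 5 produces the probability
measures and completes Theorem \ref{main1}. Section 6 proves Theorem \ref{main2}. Appendix A
contains the facts about zeros that are used throughout, and Appendix B checks the examples.

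\section{History and Notation}

The model is due to Dyson \cite{Dy}, and Baker \cite{Ba} connected it with Wilson's recursion.
Bleher and Sinai \cite{BS} constructed a non-Gaussian fixed point for $d$ slightly below $4$.
They also proved the critical limit theorem for a class of single-spin laws close to it.
Collet and Eckmann \cite{CE} developed this perturbative analysis as a bifurcation problem;
see also the survey \cite{BM}. Gaw\c{e}dzki and Kupiainen \cite{GK} treated large $n$.
Koch and Wittwer \cite{KW1,KW2,KW3} constructed the scalar fixed point in $d=3$ for particular
block sizes, at first with computer assistance. In \cite{KW3} they obtained an entire density
bounded by $\exp(-cx^6)$. Hara, Hattori and Watanabe \cite{HHW} proved that the critical Ising
limit is Gaussian in $d=4$.

In the limit $N\to1$ the fixed point equation becomes an ordinary differential equation.
For that equation Felder \cite{Fe} obtained $k$-well solutions in the full range $2<d<2k/(k-1)$.
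For the actual map \eqref{RG}, the branches have been followed numerically \cite{PPW}.
We know of no earlier proof that they persist through this range, and of no earlier proof of
Theorem \ref{main2} for the Ising model, even in $d=3$. This account reflects the literature
known to us, and very recent work may be missing from it.

Our approach is taken from Strauss and Suzuki \cite{SS}, who studied steady gas discharges.
They follow a global branch from the sparking voltage, show that the sign of the densities
persists along it, and use that sign to restrict how the branch can end. Here the dimension plays
the part of the voltage, and the sign pattern of $f'$ plays the part of positivity.
We use degree theory in place of their analytic continuation, because $\cR$ is not defined on
a neighborhood of $1$ in $L^2(\gamma)$. The use of nodal counts in global bifurcation goes back
to Rabinowitz \cite{Ra}, and Appendix A is the classical oscillation theory of Kellogg,
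Gantmacher and Krein \cite{GaK}. In Section 6 we use the monotone quotient of the nonlinear
power method \cite{Bo}, and we adapt Matano's convergence argument \cite{Ma}.

We now collect some formulas. Put $\theta=n/2$. Completing the square shows that, for $c\ge0$
and $D=1+c(1-q)$,
\begin{equation}\label{gauss}
P\big(e^{-c|\cdot|^2/2}Y\big)(x)=D^{-\theta}e^{-qc|x|^2/(2D)}\,
\E\,Y\Big(\frac{\alpha x}{D}+\sqrt{\frac{1-q}{D}}\,\xi\Big).
\end{equation}
The choice $c=Nb$ gives $D=Nq$, and hence the standard conjugacy
\begin{equation}\label{conj}
\cR f_\nu(x)=(Nq)^{-\theta}e^{-b|x|^2/2}\,
\E\,Z_\nu\Big(\frac{x+\sqrt J\xi}{\sigma}\Big)^N=\text{const}\cdot f_{\cD\nu}(x).
\end{equation}
Another consequence is
\begin{equation}\label{bump}
\cR\big(ae^{-c|\cdot-x_0|^2/2}\big)(x)=\frac{a^N}{(1+Jc)^{\theta}}\,e^{-T(c)|x-x_0/\alpha|^2/2},
\qquad T(c)=\frac{Nqc}{1+Jc}.
\end{equation}
For $Nq>1$ we have
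\begin{equation}\label{Tc}
\frac1{T(c)}-\frac1b=\frac1{Nq}\Big(\frac1c-\frac1b\Big).
\end{equation}

Let $d\mu_\theta=t^{\theta-1}e^{-t}dt/\Gamma(\theta)$ and $H_\theta=L^2(\mu_\theta)$, which is the
radial part of $L^2(\gamma)$. On $H_\theta$ the operator $P$ becomes the operator $P_\theta$
whose kernel with respect to $\mu_\theta$ is
\begin{equation}\label{kernel}
k_\theta(t,s)=(1-q)^{-\theta}e^{-\frac{q(t+s)}{1-q}}
\sum_{m\ge0}\frac{\Gamma(\theta)}{m!\,\Gamma(\theta+m)}\Big(\frac{qts}{(1-q)^2}\Big)^m .
\end{equation}
We use this definition for every $\theta>0$. The operator $P_\theta$ is compact and self-adjoint.
Its eigenvalues are $q^j$, $j\ge0$, and its eigenfunctions are the Laguerre polynomials $\ell_j$.
We normalize $\ell_j$ to have norm one and a negative leading coefficient.

The function $P_\theta g$ is entire in $t$ and depends continuously on
$(q,g)\in(0,1)\times H_\theta$, locally uniformly in $t$. Its derivative lies in $H_{\theta+1}$,
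because the $\ell_j'$ are orthogonal there with $\|\ell_j'\|^2=j/\theta$. If
$g\in C^1\cap H_\theta$ and $g'\in H_{\theta+1}$, integration by parts in each term of
\eqref{kernel} gives
\begin{equation}\label{inter}
(P_\theta g)'=qP_{\theta+1}g',\qquad P_\theta g=P_{\theta+1}\big(g-(1-q)g'\big).
\end{equation}
We need the second identity only for bounded $g$.

For a bounded, continuous, positive weight $W$, let $\lambda_0(W)>\lambda_1(W)>\cdots$ be the
eigenvalues of $h\mapsto qP_{\theta+1}(Wh)$, and put $\lambda_j(0)=0$. By Lemma \ref{A2} they are
simple and depend continuously on $(q,W)$. The eigenfunction for $\lambda_j(W)$ has exactly $j$
zeros in $[0,\infty)$, all simple and positive.

\section{Bifurcation}

In this section and the next, $q=\alpha^2$ is a free parameter in $(0,1)$. We use the following
form of the Leray--Schauder continuation theorem \cite{LS,Ra}.

\begin{thm}\label{LS}
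Let $U$ be an open subset of a Banach space $E$. Let $\Psi:[0,\infty)\times U\to E$ be continuous,
and suppose that each point has a neighborhood with relatively compact image. Let
$\Sigma=\{(\ve,u):\Psi(\ve,u)=u\}$. Suppose that $u_0$ is an isolated fixed point of $\Psi(0,\cdot)$
with nonzero index. Then the connected component of $(0,u_0)$ in $\Sigma$ has at least one of the
following properties:
\begin{enumerate}[(a)]
\item it contains a point $(0,u_1)$ with $u_1\ne u_0$;
\item it is not compact.
\end{enumerate}
\end{thm}

Our choice of $\Psi$ is guided by an a priori bound. Put
\[
M_0=(1+N)^{\theta/(N-1)},\qquad \alpha_0=N^{-1}(1+N)^{-\theta}.
\]

\begin{lem}\label{apriori}
Let $f$ be a positive fixed point of $\cR$ that attains its maximum. Then $f\le M_0$.
If $f$ is not constant, then $\alpha\ge\alpha_0$.
\end{lem}
\begin{proof}
Let $c=q/(1-q)$. Writing out $P$ shows that $e^{c|x|^2/2}f$ is the Laplace transform of a positive
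measure, so its logarithm is convex. If the maximum $M$ is attained at $x_0$, it follows that
$f\ge Me^{-c|x-x_0|^2/2}$. By \eqref{bump},
\[
M\ge f(x_0/\alpha)\ge M^N(1+Nq)^{-\theta},
\]
whence $M\le M_0$. Next, $\nabla f$ is bounded and $\nabla f=\alpha P(Nf^{N-1}\nabla f)$.
If $\nabla f\not\equiv0$, taking suprema gives $1\le\alpha NM_0^{N-1}=\alpha/\alpha_0$.
\end{proof}

Let $F\in C^1(\R)$ equal $0$ on $(-\infty,0]$, equal $u^N$ on $[0,2M_0]$, and be affine on
$[2M_0,\infty)$. Then $F'$ is bounded, and the only solutions of $F(u)=u$ are $0$ and $1$.
We look for solutions of $f=P_\theta F(f)$ in the form $f=1+\ve w$, with $\|w\|=1$ in $H_\theta$.
Define
\[
G(\ve,w)=w\int_0^1F'(1+\tau\ve w)\,d\tau,\qquad
\Psi(\ve,q,w)=\big(q+\|w\|^2-1,\ P_\theta G(\ve,w)\big)
\]
for $\ve\ge0$ and $(q,w)\in U=(0,1)\times H_\theta$.

The map $G$ is continuous into $H_\theta$ and $|G|\le C|w|$. The operator $P_\theta$ is compact and
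norm continuous in $q$. Hence $\Psi$ is continuous, and it is compact on bounded sets on which $q$
stays away from $0$ and $1$.

At a point of $\Sigma$, the function $f=1+\ve w$ solves $f=P_\theta F(f)$. So either $f>0$ or
$f\equiv0$. The function $w$ is entire, and convergence in $\Sigma$ implies locally uniform
convergence of $w$ and its derivatives. By \eqref{inter},
\begin{equation}\label{wprime}
w'=qP_{\theta+1}\big(F'(f)\,w'\big).
\end{equation}

\begin{lem}\label{index}
The fixed points of $\Psi(0,\cdot)$ are $(q_k,\pm\ell_k)$, where $q_k=N^{-1/k}$ and $k\ge1$.
Each is isolated and has index $\pm1$.
\end{lem}
\begin{proof}
For $\ve=0$ the equations are $w=NP_\theta w$ and $\|w\|=1$. This gives the list.
The derivative of $I-\Psi(0,\cdot)$ at $(q_k,\pm\ell_k)$ is
\[
(\dot q,\dot w)\mapsto\big(\mp2\langle\ell_k,\dot w\rangle,\ \
\dot w-NP_\theta\dot w\mp(k/q_k)\,\dot q\,\ell_k\big).
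\]
Suppose that this vanishes. Pairing the second component with $\ell_k$ gives $\dot q=0$.
Then $\dot w$ is a multiple of $\ell_k$, and the first component gives $\dot w=0$.
The derivative is therefore injective. Being a compact perturbation of the identity, it is invertible.
\end{proof}

\section{Global Bifurcation}

Fix $k\ge2$. Let $\Sigma_k$ be the set of points of $\Sigma$ such that
\begin{enumerate}[(i)]
\item $w'$ has exactly $k-1$ zeros in $[0,\infty)$, all simple and positive, and $w'<0$ for large $t$;
\item $f=1+\ve w\le M_0$.
\end{enumerate}
The only point of $\Sigma_k$ with $\ve=0$ is $(0,q_k,\ell_k)$. At every other point, $f$ is a
fixed point of $\cR$ of class $k$. By \eqref{wprime} and Lemma \ref{A2}, every point of
$\Sigma_k$ satisfies
\begin{equation}\label{label}
\lambda_{k-1}(F'(f))=1,\qquad(-1)^kw'(0)>0.
\end{equation}
The first relation expresses the number of zeros through an eigenvalue. This is what prevents
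zeros from entering or leaving at $t=\infty$.

\begin{lem}\label{closed}
$\Sigma_k$ is closed in $\Sigma$.
\end{lem}
\begin{proof}
Consider a limit of points of $\Sigma_k$. Condition (ii) and the equality in \eqref{label} pass to
the limit. In particular $F'(f)\not\equiv0$, so $f>0$.

The limit $w$ is not constant. Otherwise $\ve>0$ by Lemma \ref{index}, and $f$ would be a positive
constant other than $1$ with $F(f)=f$. So $w'$ is an eigenfunction for $\lambda_{k-1}$. It has
exactly $k-1$ zeros, all simple and positive. Since $w'(0)\ne0$, the inequality in \eqref{label}
persists, and so $w'<0$ for large $t$.
\end{proof}

\begin{lem}\label{open}
$\Sigma_k$ is open in $\Sigma$.
\end{lem}
\begin{proof}
Take a point of $\Sigma_k$, and choose $t_*$ larger than the zeros of its $w'$.
At all nearby points of $\Sigma$ we have $f>0$, $w'\not\equiv0$ and
$\lambda_{k-2}>1>\lambda_k$. By \eqref{wprime}, $1$ is an eigenvalue, so it must be $\lambda_{k-1}$.
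Thus $w'$ has exactly $k-1$ zeros.

By locally uniform convergence, all of these zeros lie in $(0,t_*)$, and $w'(t_*)<0$.
This proves (i). It also shows that $f$ attains its maximum in $[0,t_*]$, where $f<2M_0$ for
nearby points. Hence $F(f)=f^N$, and Lemma \ref{apriori} gives (ii).
\end{proof}

\begin{lem}\label{compact}
For each $\bar q<1$ the set $\Sigma_k\cap\{q\le\bar q\}$ is compact.
\end{lem}
\begin{proof}
On this set $\|w\|=1$ and $\ve=\|f-1\|\le M_0$. Also $q\ge\min(\alpha_0^2,q_k)$ by
Lemma \ref{apriori}. Now use Lemma \ref{closed} and the compactness of $\Psi$.
\end{proof}

We can now determine how the branch ends.

\begin{thm}\label{global}
For each $k\ge2$ there is a connected set $\cK_k\subset(0,1)\times H_\theta$ such that
\begin{enumerate}[(C1)]
\item $(q_k,1)\in\cK_k$;
\item at every other point $(q,f)$ of $\cK_k$, $f$ is a fixed point of $\cR$ of class $k$ and $f\le M_0$;
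\item every $q\in(q_k,1)$ occurs on $\cK_k$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemmas \ref{closed} and \ref{open}, the component of $(0,q_k,\ell_k)$ in $\Sigma$ lies in
$\Sigma_k$. So alternative (a) of Theorem \ref{LS} is impossible, and the component is not compact.
By Lemma \ref{compact}, the supremum of $q$ on it is $1$. Let $\cK_k$ be its image under
$(\ve,q,w)\mapsto(q,1+\ve w)$.
\end{proof}

The condition $q_k<q<1$ is the same as $2<d<2k/(k-1)$. This proves the first assertion of
Theorem \ref{main1}.

\section{Probability Densities}

A fixed point of $\cR$ describes a spin system only if it comes from a positive measure.
In this section $Nq>1$, and $f$ is any fixed point of class $k\ge2$.

\begin{lem}\label{decay}
There exist $A\ge1$ and $c_0\in(0,b)$ such that $f\le Ae^{-c_0|x|^2/2}$.
\end{lem}
\begin{proof}
Since $f$ is eventually decreasing, it has a limit $f_\infty$ at infinity, and $f_\infty=f_\infty^N$.
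Suppose that $f_\infty=1$. Then $h=f-1$ is bounded, and it is positive on some set $\{|x|\ge R\}$.
Bernoulli's inequality gives $h\ge NPh$. By iteration,
\begin{equation}\label{bern}
h(\alpha^{-j}y)\ge N^j\,\E\,h\big(y+\sqrt{1-q^j}\,\xi\big).
\end{equation}
For large $|y|$ we have $\E h(y+\xi)>0$. Indeed, the unit ball centered at $(R+2)y/|y|$ contributes
at least $ce^{-(|y|-R-1)^2/2}$, while $\{|x|\le R\}$ contributes at least $-Ce^{-(|y|-R)^2/2}$.
Letting $j\to\infty$ in \eqref{bern} contradicts the boundedness of $h$. Hence $f_\infty=0$.

Let $s(r)=\sup_{|x|\ge r}f$, and fix $\alpha_1\in(N^{-1/2},\alpha)$. Splitting the expectation in
\eqref{RG} at $|\xi|=(\alpha-\alpha_1)r$ gives
\[
s(r)\le s(\alpha_1r)^N+Ce^{-cr^2}.
\]
Choose $R$ so large that $s(\alpha_1R)\le\frac14$ and $Ce^{-cR^2/2}\le\frac14$. Then choose
$\delta\in(0,c/2]$ with $e^{-\delta R^2}\ge\frac12$. The bound $s(r)\le\frac12e^{-\delta r^2}$ holds
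on $[\alpha_1R,R]$. Because $N\alpha_1^2>1$ and $N\ge2$, it passes from $\alpha_1r$ to $r$ whenever
$r\ge R$. So it holds for all $r\ge\alpha_1R$.
\end{proof}

\begin{lem}\label{measure}
We have $f=f(0)f_\nu$, where $\nu$ is a probability measure that satisfies $\cD\nu=\nu$ and
\eqref{growth}.
\end{lem}
\begin{proof}
Say that $c$ is {\it good} if $e^{c|x|^2/2}f$ is the Laplace transform of a positive measure.
We saw that $q/(1-q)$ is good. Laplace transforms of positive measures are preserved by $N$-th
powers and, as long as they remain finite, by the Gaussian average in \eqref{gauss}. So if $c$ is good,
then $T(c)$ is good. By \eqref{Tc}, $T^j(c)\to b$. The continuity theorem for Laplace transforms
shows that $b$ is good. This defines $\nu$, and $\cD\nu=\nu$ by \eqref{conj}.

Write $Z=Z_\nu$. Lemma \ref{decay} and \eqref{bump} give
$f\le A^{N^j}\exp(-T^j(c_0)|x|^2/2)$ for all $j$. With \eqref{Tc} this yields
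\[
\log Z(x)\le CN^j+C(Nq)^{-j}|x|^2 .
\]
Choose $j$ with $\sigma^{j-1}\le|x|<\sigma^j$. Since $\sigma^2=N^2q$ and $\sigma^p=N$, we obtain the
upper bound in \eqref{growth}.

For the lower bound, note that $\nu\ne\delta_0$ because $k\ge2$. So $Z$ increases to infinity with
$|x|$. By \eqref{conj} and Jensen's inequality,
\[
\log Z(\sigma x)-C\ge N(\log Z(x)-C)
\]
for some constant $C$. We iterate this from a point where $\log Z>C$.
\end{proof}

\begin{lem}\label{density}
We have $|Z_\nu(iy)|\le Ce^{-c|y|^p}$ for $y\in\R^n$. Hence $\nu$ has an entire density.
\end{lem}
\begin{proof}
Put $f^y(x)=f(0)e^{-b|x|^2/2}|Z(x+iy)|$ and $m(y)=\sup_xf^y(x)$. Then $0\le f^y\le f$, and $m$ is
continuous by \eqref{growth}. The equation for $Z$ given by \eqref{conj} also holds at complex
arguments. Taking absolute values in it and using \eqref{gauss}, we find
\begin{equation}\label{sub}
f^{\sigma y}\le\cR f^y,\qquad m(\sigma y)\le m(y)^N .
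\end{equation}

Choose $\delta>0$ such that $|Z(iy)|<1$ for $\delta\le|y|\le\sigma\delta$, and fix such a $y$.
Let $u_j=\cR^jf^y\le f$ and $I_j=\int u_jf^Nd\gamma$. The self-adjointness of $P$ gives
\[
I_j-I_{j+1}=\int u_jf\,\big(f^{N-1}-u_j^{N-1}\big)\,d\gamma\ge0 .
\]
For $j\ge1$ the $u_j$ are uniformly Lipschitz and dominated by $f$, so they are precompact in the
supremum norm. Any limit $u$ satisfies $u(f-u)=0$, so $u\equiv0$ or $u\equiv f$. The latter is
excluded because $I_j\le I_0<\int f^{N+1}d\gamma$. Thus $m(\sigma^jy)\le\sup u_j\to0$.

By compactness and \eqref{sub}, there is a $j_0$ such that $m(\sigma^jy)\le2^{-N^{j-j_0}}$ for all
$j\ge j_0$ and all $\delta\le|y|\le\sigma\delta$. Since $|Z(iy)|\le m(y)/f(0)$, the bound follows.
As $p>1$, Fourier inversion gives an entire density.
\end{proof}

The proof of Theorem \ref{main1} is complete.

\section{Bounded Orbits}

We turn to the spin system \eqref{gibbs}. From now on $2<d<4$, so that $Nq^2>1$, and $\rho$ is
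admissible. Write
\[
f_m=f_{\nu_m},\qquad \chi_m=\tfrac1n\E|X_m|^2,\qquad\text{so that } f_m(0)=1,\quad f_m'(0)=\chi_m-b.
\]
The function $f_0=e^{-bt}Z_\rho(\sqrt\beta x)$ tends to zero at infinity and is log-concave in $t$.
By \eqref{conj} and Lemma \ref{A3}, every $f_m$ has these two properties.

Let $f$ be a positive multiple of some $f_m$, and put $\psi=f'+bf$. Then $\psi>0$, because
$Z_{\nu_m}'>0$. Since $q-b(1-q)=1/N$, the identities \eqref{inter} give
\begin{equation}\label{two}
(\cR f)'=Nq\,P_{\theta+1}(f^{N-1}f'),\qquad(\cR f)'+b\cR f=P_{\theta+1}(f^{N-1}\psi).
\end{equation}
The quotient $\eta_m=f'/\psi=1-bZ_{\nu_m}/Z_{\nu_m}'$ is nonincreasing in $t$, by log-concavity.

\begin{lem}\label{high}
The set $\{\beta>0:\chi_m<b\text{ for some }m\}$ is an interval $(0,\beta_c)$ with
$0<\beta_c\le\infty$. For $\beta$ in this set, $\chi_m\to0$ and $f_m\to e^{-bt}$ boundedly.
\end{lem}
\begin{proof}
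The set is open, and it contains all small $\beta$ because $\chi_0$ is proportional to $\beta$.
Let $\tilde\beta>\beta$, with corresponding functions $\tilde f_m$. The convexity of $\log Z_\rho$
in $x$ shows that $\tilde f_0/f_0$ is nondecreasing in $t$. By Lemma \ref{A3}, so is
$\tilde f_m/f_m$. Hence $\chi_m$ is nondecreasing in $\beta$, and the set is an interval.

By \eqref{two}, $\eta_{m+1}(t)$ is $Nq$ times an average of $\eta_m$. So if
$\eta_m(0)=1-b/\chi_m<0$, then $\eta_{m+j}(0)\le(Nq)^j\eta_m(0)\to-\infty$. Thus $\chi_m\to0$.
Finally, $e^{-bt}\le f_m\le e^{-(b-\chi_m)t}$ by log-concavity.
\end{proof}

In the rest of this section $\|\cdot\|$ is the norm of $L^{N+1}(\gamma)$. For bounded positive $f$
define the scale invariant quotients
\[
\cE(f)=\frac{\int f^N\cR f\,d\gamma}{\|f\|^{2N}},\qquad\Lambda(f)=\frac{\|\cR f\|}{\|f\|^N}.
\]
They satisfy
\begin{equation}\label{lyap}
\cE(f)\le\Lambda(f)\le\cE(\cR f).
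\end{equation}
The first inequality is H\"older's, and equality holds only if $\cR f$ is a multiple of $f$.
For the second, let $\|f\|=1$ and $g=\cR f/\Lambda(f)$. The Schwarz inequality for the positive
operator $P$ gives $\Lambda(f)=\int g^NP(f^N)\,d\gamma\le\cE(g)^{1/2}\cE(f)^{1/2}$, and we apply
the first inequality to $\cE(f)$.

\begin{lem}\label{bounded}
We have $\beta_c<\infty$. There is a constant $C$ such that $\Lambda(f_m)\le C$ and
$f_m\le C\|f_m\|$ for all $m$ and all $\beta\le\beta_c$.
\end{lem}
\begin{proof}
For $\beta<\beta_c$, Lemma \ref{high} and \eqref{lyap} give $\Lambda(f_m)\le\cE(e^{-bt})$.
By continuity this also holds at $\beta_c$, if $\beta_c$ is finite.

Let $g_m=f_m/\|f_m\|$, so that $g_{m+1}=\cR g_m/\Lambda(f_m)$. Let $g_m$ attain its maximum $a_0$
at $x_0$. Since $\log Z_{\nu_m}$ is convex in $x$, we have $g_m\ge a_0e^{-b|x-x_0|^2/2}$.
By \eqref{bump},
\[
g_{m+j}\ge a_je^{-b|x-\alpha^{-j}x_0|^2/2},\qquad a_{j+1}=a_j^N/C_1,\qquad
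C_1=(Nq)^\theta\cE(e^{-bt}).
\]
If $a_0^{N-1}>C_1$, then $\log a_j$ grows like $N^j$, which is faster than $\alpha^{-2j}$.
Then $g_{m+j}\to\infty$ uniformly on the unit ball, contrary to $\|g_{m+j}\|=1$.
Hence $g_m\le C_1^{1/(N-1)}$.

Suppose that $\beta_c=\infty$. Then $g_0\le C$ and $\|g_0\|=1$ for all $\beta$. So $g_0\ge\frac12$
at some point of a ball $\{|x|\le R\}$ that does not depend on $\beta$. For a unit vector $e$ we
deduce
\[
Z_\rho(R\sqrt\beta e)\le\frac{Z_\rho(2R\sqrt\beta e)}{Z_\rho(R\sqrt\beta e)}\le2Ce^{2bR^2},
\]
where the first inequality is the convexity of $\log Z_\rho$. This is false for large $\beta$.
\end{proof}

Now set $\beta=\beta_c$. By \eqref{lyap} and Lemma \ref{bounded}, $\Lambda_m=\Lambda(f_m)$
increases to a finite positive limit $\Lambda_\infty$. Define
\[
u_m=g_m\prod_{j\ge0}\Lambda_{m+j}^{-1/N^{j+1}} .
\]
Then $u_{m+1}=\cR u_m$, the $u_m$ are uniformly bounded, and
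$\|u_m\|\to\Lambda_\infty^{-1/(N-1)}$. So $\{u_m\}$ is precompact in $H_\theta$, and each convergent
subsequence also converges locally uniformly with all derivatives. Let $\Omega$ be the set of its
limit points.

\begin{lem}\label{limit}
The set $\Omega$ is connected. Either $\Omega=\{1\}$, or $\Omega$ consists of fixed points of class $2$.
\end{lem}
\begin{proof}
Let $u\in\Omega$. By \eqref{lyap} and bounded convergence, $\cE(u)=\Lambda(u)=\Lambda_\infty$.
So $\cR u$ is a multiple of $u$, and comparing norms gives $\cR u=u$. In particular $u>0$.
It follows that $u_{m+1}-u_m\to0$ in $H_\theta$, so $\Omega$ is connected.

The function $u$ is log-concave in $t$, and $u'(0)\ge0$ because $\chi_m\ge b$. If $u$ is constant,
then $u\equiv1$ and $\lambda_1(Nu^{N-1})=Nq^2>1$.

If $u$ is not constant, then $u'$ is an eigenfunction with eigenvalue $1$, by \eqref{two}.
So $u'(0)>0$, and by log-concavity $u'$ has at most one zero. If it had none, $u$ would increase to
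a limit $u_\infty=u_\infty^N$. Then $u<1$, which contradicts $\int u\,d\gamma=\int u^Nd\gamma$.
Therefore $u$ has class $2$ and $\lambda_1(Nu^{N-1})=1$.

The continuous function $u\mapsto\lambda_1(Nu^{N-1})$ thus takes only the values $1$ and $Nq^2$
on the connected set $\Omega$. So it is constant.
\end{proof}

\begin{lem}\label{notgauss}
$\Omega\ne\{1\}$.
\end{lem}
\begin{proof}
Let $\psi_m=u_m'+bu_m$. For $0<t_0<t_1$ put
\[
\Delta_m(t_0,t_1)=u_m'(t_0)\psi_m(t_1)-u_m'(t_1)\psi_m(t_0).
\]
Since $\eta_m$ is nonincreasing, $\Delta_m\ge0$. Since $p_0<2$, $\eta_0$ is not constant, so
$\Delta_0\not\equiv0$.

Let $Q$ be the exterior square of $P_{\theta+1}$. It acts on functions on $\{t_0<t_1\}$, and its
kernel is a $2\times2$ determinant, which is positive by Lemma \ref{A1}. Its norm is $1\cdot q$.
By \eqref{two},
\begin{equation}\label{Delta}
\Delta_{m+1}=Nq\,Q\big[(u_m\otimes u_m)^{N-1}\Delta_m\big].
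\end{equation}
In particular $\Delta_m>0$ for $m\ge1$.

The compression of $Q$ to $\{t_1<R\}$ has a largest eigenvalue $q_R$, with an eigenfunction
$e_R\ge0$, and $q_R\to q$ as $R\to\infty$. As $Nq^2>1$, we may fix $R$ with $Nq\,q_R>1$.
By \eqref{Delta}, the numbers $I_m=\langle e_R,\Delta_m\rangle>0$ satisfy
\[
I_{m+1}\ge Nq\,q_R\,\big(\min_{[0,R]}u_m\big)^{2(N-1)}I_m .
\]
If $u_m\to1$, this forces $I_m\to\infty$. But $u_m'\to0$ uniformly on $[0,R]$, so $I_m\to0$.
This is a contradiction.
\end{proof}

It remains to show that the whole orbit converges.

\begin{thm}\label{conv}
At $\beta=\beta_c$, the sequence $u_m$ converges to a fixed point of class $2$.
\end{thm}
\begin{proof}
The difference $h$ of two distinct elements of $\Omega$ satisfies $h=P_\theta(Wh)$ with a bounded,
continuous, positive $W$. So $h(0)\ne0$ by Lemma \ref{A2}. Suppose that $\Omega$ has more than one
element. Then $\{u(0):u\in\Omega\}$ is a nondegenerate interval. Choose $u\in\Omega$ with $u(0)$ in
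its interior, and put $h_m=u_m-u$.

We have $h_{m+1}=P_\theta(W_mh_m)$, where $W_m=\sum_{i=0}^{N-1}u_m^iu^{N-1-i}>0$. By
\eqref{growth} and the assumption $p_0\ne p$, the entire function $h_0$ does not vanish for large $t$.
So it has finitely many sign changes. No $h_m$ vanishes identically, since $P_\theta$ is injective.

By Lemma \ref{A1}(b), the number of sign changes of $h_m$ is nonincreasing, hence eventually
constant. By Lemma \ref{A1}(c), the sign of $h_m(0)$ is then eventually constant. This is impossible,
because $u_m(0)$ has limit points on both sides of $u(0)$.
\end{proof}

Let $\nu$ be the measure that Lemma \ref{measure} associates with the limit $u$. Then
$Z_{\nu_m}=e^{bt}u_m/u_m(0)$ converges to $Z_\nu$ at every point of $\R^n$. Hence $\nu_m\to\nu$
weakly and with all moments. Together with Lemmas \ref{high} and \ref{bounded}, this proves
Theorem \ref{main2}.

\appendix
\section{Zeros and Eigenvalues}

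Here $\theta>0$ and $q\in(0,1)$ are arbitrary. For entire functions $v_0,\dots,v_j$ put
\[
[v_0,\dots,v_j](t_0,\dots,t_j)=\frac{\det\big(v_i(t_l)\big)}{\prod_{l<l'}(t_{l'}-t_l)} .
\]
This is a symmetric function of the $t_l$, and it extends continuously to coincident points.
If it does not vanish on $[0,\infty)^{j+1}$, then a nontrivial combination of the $v_i$ has at most
$j$ zeros in $[0,\infty)$, counted with multiplicity. Let $S(g)$ be the number of sign changes of
$g$ in $(0,\infty)$.

\begin{lem}\label{A1}
Let $g\in H_\theta$ be continuous and not identically zero, with $S(g)<\infty$.
\begin{enumerate}[(a)]
\item If $0<s_0<\dots<s_j$, then $[k_\theta(\cdot,s_0),\dots,k_\theta(\cdot,s_j)]>0$ on
$[0,\infty)^{j+1}$.
\item $P_\theta g$ has at most $S(g)$ zeros in $[0,\infty)$, counted with multiplicity.
\item If $S(P_\theta g)=S(g)$, then $P_\theta g(0)$ is nonzero and has the sign that $g$ has before
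its first sign change.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Apply the Cauchy--Binet formula to \eqref{kernel}. Up to a positive factor, the determinant is
a sum, with positive coefficients, of the products $\det(t_l^{m_i})\det(s_l^{m_i})$ over
$m_0<\dots<m_j$. Each $\det(t_l^{m_i})$ is the Vandermonde determinant times a Schur polynomial.
That polynomial has nonnegative coefficients and equals $1$ when $m_i=i$. This proves (a).

(b) Let $j=S(g)$, and divide $(0,\infty)$ into consecutive intervals $E_0,\dots,E_j$ on which $g$
alternates in sign. We may assume $g\ge0$ on $E_0$. Then $P_\theta g=\sum(-1)^iv_i$, where
$v_i=P_\theta(|g|1_{E_i})$. Integrating (a) gives $[v_0,\dots,v_j]>0$.

(c) Let $t_0=0$, and let $t_1<\dots<t_j$ be the sign changes of $P_\theta g$. In $\det(v_i(t_l))$
replace $v_0$ by $\sum(-1)^iv_i$. We obtain
\[
\det(v_i(t_l))_{i,l\ge0}=P_\theta g(0)\,\det(v_i(t_l))_{i,l\ge1},
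\]
and both determinants are positive.
\end{proof}

\begin{lem}\label{A2}
Let $W$ be bounded, continuous and positive. The eigenvalues $\kappa_0>\kappa_1>\cdots>0$ of
$h\mapsto P_\theta(Wh)$ are simple. The eigenfunction $h_j$ has exactly $j$ zeros in $[0,\infty)$,
all simple and positive. Each $\kappa_j$ is continuous under convergence of $q$ and bounded
pointwise convergence of $W$. This includes the limit $W\equiv0$, for which $\kappa_j=0$.
\end{lem}
\begin{proof}
The $\kappa_j$ are the eigenvalues of the compact, positive, injective operator
$\sqrt W P_\theta\sqrt W$. By Lemma \ref{A1}(a), its $(j+1)$-st exterior power has a positive kernel
on $\{t_0<\dots<t_j\}$. By the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}, the largest
eigenvalue $\kappa_0\cdots\kappa_j$ of that power is simple, and its eigenfunction has one sign.
Hence $\kappa_j>\kappa_{j+1}$, and $\det(h_i(t_l))$ has one sign.

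Inserting this determinant into its eigenvalue equation and using Lemma \ref{A1}(a) again, we see
that $[h_0,\dots,h_j]$ does not vanish on $[0,\infty)^{j+1}$. So $h_j$ has at most $j$ zeros,
counted with multiplicity.

Suppose that $h_j$ changes sign only at $\tau_1,\dots,\tau_i$, with $i<j$. The function
\[
t\mapsto[h_0,\dots,h_i](t,\tau_1,\dots,\tau_i)\prod_l(t-\tau_l)
\]
is a combination of $h_0,\dots,h_i$, and it changes sign at exactly the same points.
It cannot be orthogonal to $h_j$ in $L^2(Wd\mu_\theta)$, which is a contradiction.
So $S(h_j)=j$, and the assertion about zeros follows.

Finally, the $\kappa_j$ are also the eigenvalues of $P_\theta^{1/2}WP_\theta^{1/2}$. This operator
converges in norm, because $P_\theta^{1/2}$ is compact and norm continuous in $q$, while
multiplication by $W$ converges strongly.
\end{proof}

\begin{lem}\label{A3}
Let $g_1,g_2\in H_\theta$ with $g_2>0$. If $g_1/g_2$ is monotone, then $P_\theta g_1/P_\theta g_2$
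is monotone in the same sense. If $g\in C^1$ is bounded, positive and log-concave in $t$, with
$g'\in H_{\theta+1}$, then $P_\theta g$ is log-concave in $t$.
\end{lem}
\begin{proof}
The first assertion follows from the Cauchy--Binet formula and Lemma \ref{A1}(a) with $j=1$.
It shows that $Y=P_{\theta+1}g'/P_{\theta+1}g$ is nonincreasing. By \eqref{inter}, we have
$1-(1-q)Y>0$ and
\[
(\log P_\theta g)'=\frac{qY}{1-(1-q)Y}.
\]
The right side is an increasing function of $Y$.
\end{proof}

\section{Admissible Spins}

We check the examples from the Introduction. Note that $1<p<4/3$ when $2<d<4$.

\begin{lem}
Let $2<d<4$. The uniform measure on the unit sphere of $\R^n$ is admissible. So is every density
proportional to $\exp(-a_4|s|^4-a_2|s|^2)$ with $a_4>0$ and $a_2\in\R$.
\end{lem}
\begin{proof}
For the sphere, which is $\{\pm1\}$ if $n=1$, we have $Z_\rho=\prod_l(1+2t/z_l^2)$. Here the $z_l$
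are the positive zeros of the Bessel function of order $\theta-1$. So $\log Z_\rho$ is concave in
$t$. It is asymptotic to $|x|$, so $p_0=1$.

For the quartic density, let $g$ be its product with $e^{|s|^2/(2(1-q))}$. Then $g$ satisfies the
hypotheses of Lemma \ref{A3}, and
\[
Pg(x)=\text{const}\cdot e^{-q|x|^2/(2(1-q))}Z_\rho\big(\alpha x/(1-q)\big).
\]
So $\log Z_\rho$ is concave in $t$. Laplace's method gives $p_0=4/3$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} G. A. Baker, Jr., Ising model with a scaling interaction,
Phys. Rev. B 5 (1972), 2622--2633.
\bibitem{BM} P. M. Bleher and P. Major, Critical phenomena and universal exponents in statistical
physics. On Dyson's hierarchical model, Ann. Probab. 15 (1987), 431--477.
\bibitem{BS} P. M. Bleher and Ya. G. Sinai, Critical indices for Dyson's asymptotically-hierarchical
models, Comm. Math. Phys. 45 (1975), 247--278.
\bibitem{Bo} D. W. Boyd, The power method for $\ell^p$ norms, Linear Algebra Appl. 9 (1974), 95--101.
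\bibitem{CE} P. Collet and J.-P. Eckmann, {\it A Renormalization Group Analysis of the Hierarchical
Model in Statistical Mechanics}, Lecture Notes in Physics 74, Springer, 1978.
\bibitem{Dy} F. J. Dyson, Existence of a phase-transition in a one-dimensional Ising ferromagnet,
Comm. Math. Phys. 12 (1969), 91--107.
\bibitem{Fe} G. Felder, Renormalization group in the local potential approximation,
Comm. Math. Phys. 111 (1987), 101--121.
\bibitem{GaK} F. R. Gantmacher and M. G. Krein, {\it Oscillation Matrices and Kernels and Small
Vibrations of Mechanical Systems}, AMS Chelsea, 2002.
\bibitem{GK} K. Gaw\c{e}dzki and A. Kupiainen, Non-Gaussian fixed points of the block spin
transformation. Hierarchical model approximation, Comm. Math. Phys. 89 (1983), 191--220.
\bibitem{HHW} T. Hara, T. Hattori and H. Watanabe, Triviality of hierarchical Ising model in four
dimensions, Comm. Math. Phys. 220 (2001), 13--40.
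\bibitem{KW1} H. Koch and P. Wittwer, A non-Gaussian renormalization group fixed point for
hierarchical scalar lattice field theories, Comm. Math. Phys. 106 (1986), 495--532.
\bibitem{KW2} H. Koch and P. Wittwer, On the renormalization group transformation for scalar
hierarchical models, Comm. Math. Phys. 138 (1991), 537--568.
\bibitem{KW3} H. Koch and P. Wittwer, A nontrivial renormalization group fixed point for the
Dyson--Baker hierarchical model, Comm. Math. Phys. 164 (1994), 627--647.
\bibitem{LS} J. Leray and J. Schauder, Topologie et \'equations fonctionnelles,
Ann. Sci. \'Ecole Norm. Sup. 51 (1934), 45--78.
\bibitem{Ma} H. Matano, Convergence of solutions of one-dimensional semilinear parabolic equations,
J. Math. Kyoto Univ. 18 (1978), 221--227.
\bibitem{PPW} K. Pinn, A. Pordt and C. Wieczerkowski, Algebraic computation of hierarchical
renormalization group fixed points and their $\ve$-expansions, J. Stat. Phys. 77 (1994), 977--1005.
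\bibitem{Ra} P. H. Rabinowitz, Some global results for nonlinear eigenvalue problems,
J. Funct. Anal. 7 (1971), 487--513.
\bibitem{RS} M. Reed and B. Simon, {\it Methods of Modern Mathematical Physics IV},
Academic Press, 1978.
\bibitem{SS} W. A. Strauss and M. Suzuki, Steady states of gas ionization with secondary emission,
arXiv:2003.10796.
\end{thebibliography}

\end{document}
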